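\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\rto}{\dashrightarrow}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Non--ruled quadric bundles]{Non--ruled quadric bundles up to the Tsen--Lang bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quadric bundle of rank $r>2^n$ over a complex variety $B$ of dimension $n$ is ruled, by the Tsen--Lang theorem. We prove that this bound is sharp: for every $B$ and every $3\le r\le 2^n$ there is a quadric bundle of rank $r$ over $B$ which is not ruled, and not even stably birational to a variety of smaller dimension. For $B=\PP^n$ one can take a very general hypersurface of bidegree $(d,2)$ in $\PP^n\times\PP^{r-1}$ with $d\ge 2n+1$. We also give explicit unirational examples over $\QQ$, and smooth projective families containing both rational and non--ruled varieties.
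\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a complex variety of dimension $n$ and let $r\ge3$. By a \emph{quadric bundle of rank $r$} over $B$ we mean a variety $X$ with a dominant morphism $X\to B$ whose generic fibre is a smooth quadric in $\PP^{r-1}$. Thus $\dim X=n+r-2$, and $X$ is covered by rational curves. The \emph{ruledness problem} asks whether $X$ is \emph{ruled}, i.e., birational to $Y\times\PP^1$ for some variety $Y$. The birational map is not required to be compatible with the projection to $B$. This is the source of the difficulty when $B$ contains many rational curves, and in particular when $B=\PP^n$.

There is one classical sufficient condition, see \cite{Lang}.

\begin{theorem}[Tsen--Lang]\label{thm:TL}
If $r>2^n$, then $X\to B$ has a rational section. Hence $X$ is birational to $B\times\PP^{r-2}$.
\end{theorem}

Below this bound, much is known about rationality. The examples of Artin and Mumford \cite{AM} and of Colliot-Th\'el\`ene and Ojanguren \cite{CTO} are unirational quadric bundles which are not stably rational. The specialization method of Voisin \cite{Voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} was applied to the case $(n,r)=(2,4)$ by Hassett, Pirutka and Tschinkel \cite{HPT}. The whole range was then covered in \cite{S1}.

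\begin{theorem}[Schreieder]\label{thm:Sch}
If $3\le r\le 2^n$, there are unirational quadric bundles of rank $r$ over a rational base of dimension $n$ which are not stably rational.
\end{theorem}

The conclusion of this theorem is unaffected by multiplying with $\PP^1$, so it does not exclude ruledness. For conic bundles, i.e., for $r=3$, non--ruled examples over rational bases come from Sarkisov's rigidity theorem \cite{Sarkisov} and from Koll\'ar's reduction to positive characteristic \cite{Ko95,Ko00}. In arbitrary rank, the theorem of Karpenko and Merkurjev \cite{KM} gives a criterion for the generic fibre not to be ruled over $\CC(B)$. It says nothing about rulings whose curves move in the base. To our knowledge, the following has remained open.

\begin{problem}\label{prob:main}
For which pairs $(n,r)$ is there a non--ruled quadric bundle of rank $r$ over $\PP^n$? In particular, is the bound in Theorem \ref{thm:TL} sharp for ruledness?
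\end{problem}

We solve Problem \ref{prob:main}, for every base and in a stable form. Call a complex variety $X$ \emph{stably $2$--incompressible} if, for every dominant rational map
\[
\phi\colon Y\times\PP^N\rto X \qquad\text{with}\quad \dim Y<\dim X,
\]
all closed points of the generic fibre of $\phi$ have even degree over $\CC(X)$. Such an $X$ is not stably birational to any variety of smaller dimension (see Lemma \ref{lem:inc}). In particular it is neither ruled nor stably rational, if it has positive dimension.

\begin{theorem}\label{thm:main}
Let $3\le r\le 2^n$. Then:
\begin{enumerate}[(i)]
\item a very general complex hypersurface of bidegree $(d,2)$ in $\PP^n\times\PP^{r-1}$ is stably $2$--incompressible if $d\ge2n+1$, and also if $r\le2^{n-1}$ and $d\ge n+2$;
\item over every complex variety $B$ of dimension $n$ there is a stably $2$--incompressible quadric bundle of rank $r$.
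\end{enumerate}
\end{theorem}

So all quadric bundles of rank $r$ over $B$ are ruled if and only if $r>2^n$.

After some preliminaries in \S\ref{sec:prel}, we study in \S\ref{sec:two} a quadric fibration in characteristic $2$ which degenerates along a smooth hypersurface $\Delta\subset\PP^n$. The sections of the adjoint system $|K_{\PP^n}+\Delta|$ are $n$--forms with a pole along $\Delta$. We show that, pulled back to the fibration, they are constant along every rational curve, over any field. These forms separate the points of the base. As a consequence, a rational self--map which is joined to the identity by a chain of rational curves must preserve each fibre, and the theory of quadratic forms can be applied to it. In \S\ref{sec:thm} we lift this to characteristic $0$ and prove Theorem \ref{thm:main}. In \S\ref{sec:appl} we give explicit unirational examples, and we deduce that ruledness is not a deformation invariant of smooth projective varieties of any dimension at least $4$.

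Several ingredients come from earlier work. The use of differential forms on a reduction modulo $p$ is due to Koll\'ar \cite{Ko95}. It was combined with the specialization method by Totaro \cite{To16}, and conic bundles in characteristic $2$ were studied for this purpose in \cite{ABBB}. The diagonal part of our equation is a subform of a Pfister form, as in \cite{CTO,S1}. The idea of avoiding a resolution of the special fibre, by showing that the invariant vanishes over the degenerate locus, is Schreieder's \cite{S1,S2}. For the fibres we use Totaro's extension \cite{To08} of the Karpenko--Merkurjev theorem to singular quadrics.

\subsection*{Notation}
Varieties are irreducible and reduced. The generic fibre of a rational map is that of the morphism defined on its domain. We set $\kk=\overline{\mathbb F}_2$. For a ring or a scheme over $\kk$, the symbol $\Omega^j$ always denotes K\"ahler $j$--forms over $\kk$. A bar denotes reduction modulo the maximal ideal of a valuation ring. Given elements $s_1,s_2,\ldots$ of a ring and a finite set $I$ of indices, we write $s^I=\prod_{i\in I}s_i$.

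\section{Preliminaries}\label{sec:prel}

\subsection{$R$--equivalence}
Let $V$ be a projective scheme over a field $F$. Two points of $V(F)$ are \emph{directly linked} if they are the images of two points of $\PP^1(F)$ under an $F$--morphism $\PP^1_F\to V$. The equivalence relation generated by direct linkage is called \emph{$R$--equivalence}. If $V$ is defined over a subfield of $F$, we apply this to $V_F$.

The next lemma is due to Madore and Koll\'ar, see \cite{Ko04}. We recall the proof, because our special fibres are singular and may be reducible.

\begin{lemma}\label{lem:spec}
Let $A$ be a discrete valuation ring with fraction field $M$ and residue field $F$, and let $\mathcal V$ be a projective $A$--scheme. If two points of $\mathcal V(M)$ are directly linked, their specializations in $\mathcal V(F)$ are $R$--equivalent.
\end{lemma}

\begin{proof}
The rational map $\PP^1_A\rto\mathcal V$ given by the link becomes a morphism on a regular scheme $S$, obtained from $\PP^1_A$ by finitely many blow--ups of closed points. It suffices to prove that any two $F$--points of the special fibre of $S$ are $R$--equivalent.

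This holds for $\PP^1_A$. Suppose it holds for $S$, and let $S'\to S$ be the blow--up of a closed point $z$. Every non--constant morphism from $\PP^1_F$ to the special fibre of $S$ lifts to $S'$. If two distinct $F$--points of $S'$ have the same image in $S$, then this image is $z$ and the exceptional curve is $\PP^1_F$, so they are directly linked. Hence the assertion holds for $S'$.
\end{proof}

\subsection{Stably incompressible varieties}
Stable $2$--incompressibility depends only on the function field.

\begin{lemma}\label{lem:inc}
Let $X$ be a complex variety.
\begin{enumerate}[(i)]
\item If $X$ is stably $2$--incompressible, then it is not stably birational to a variety of smaller dimension, and every generically finite dominant rational map from a ruled variety to $X$ has even degree.
\item Suppose $X$ is not stably $2$--incompressible. Let $V$ be a projective $\CC$--scheme and let $\xi\in V(\CC(X))$. Then there are a finite extension $M$ of $\CC(X)$ of odd degree, a closed subvariety $Z\subset V$ with $\dim Z<\dim X$, and a point of $Z(M)$ which is directly linked to $\xi$ in $V(M)$.
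\end{enumerate}
\end{lemma}

\begin{proof}
If $Y\times\PP^N$ is birational to $X\times\PP^a$, the generic fibre of the induced map $Y\times\PP^N\rto X$ is rational over $\CC(X)$, so it has points of degree $1$. This gives the first assertion in (i). The second is the case $N=1$, $\dim Y=\dim X-1$ of the definition.

For (ii), take $\phi\colon Y\times\PP^N\rto X$, with $\dim Y<\dim X$, whose generic fibre has a closed point $(y,a)$ with residue field $M$ of odd degree. Regard $\xi$ as a rational map $X\rto V$, and let $U$ be the domain of $\psi=\xi\circ\phi$. Then $(y,a)\in U(M)$ and $\psi(y,a)=\xi$.

The fibre of $U$ over $y\in Y(M)$ is a non--empty open subset of $\PP^N_M$. Since $\PP^N(\CC)$ is dense in $\PP^N_M$, this fibre contains a point $a_0\in\PP^N(\CC)$. Restricting $\psi(y,\cdot)$ to the line through $a$ and $a_0$, we see that $\xi$ is directly linked to $\psi(y,a_0)$; if $a=a_0$, use a constant map. We take for $Z$ the closure of $\psi(U\cap(Y\times\{a_0\}))$.
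\end{proof}

\subsection{Differentials in characteristic two}\label{ssec:diff}
Let $E$ be a finitely generated extension of $\kk$. The dimension of $\Omega^1_E$ is the transcendence degree of $E$. Elements $a_1,\ldots,a_l\in E$ are \emph{$2$--independent} if the $2^l$ products $a^I$ are linearly independent over the subfield $E^2$ of squares. This is equivalent to $da_1\wedge\cdots\wedge da_l\ne0$. If $E'/E$ is separable, not necessarily algebraic, then $\Omega^1_E\otimes_EE'\to\Omega^1_{E'}$ is injective, so $2$--independence is preserved. For these facts see \cite[\S26]{Matsumura}.

Let $\cO$ be a discrete valuation ring containing $\kk$, with uniformizer $t$ and residue field $E$. By the conormal sequence one has
\begin{equation}\label{eq:ker}
\ker\big(\Omega^j_\cO\to\Omega^j_E\big)=t\,\Omega^j_\cO+dt\wedge\Omega^{j-1}_\cO .
\end{equation}

\subsection{Quadrics}
Let $q$ be an anisotropic quadratic form in $r\ge3$ variables over a field $K$, and let $Q\subset\PP^{r-1}_K$ be its quadric. By Springer's theorem all closed points of $Q$ have even degree, see \cite[Corollary 18.5]{EKM}. The \emph{first Witt index} $i_1(q)$ is the largest dimension of a linear subspace of $K(Q)^r$ on which $q$ vanishes identically.

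The following holds in any characteristic, and $Q$ need not be smooth.

\begin{theorem}[{Karpenko--Merkurjev \cite{KM}, Totaro \cite[Theorem 5.1]{To08}}]\label{thm:KMT}
Let $T$ be a complete variety over $K$ whose closed points all have even degree. If $T$ has a point over a finite extension of $K(Q)$ of odd degree, then
\[
\dim T\ge\dim Q-i_1(q)+1 .
\]
\end{theorem}

\section{A quadric fibration in characteristic two}\label{sec:two}

Fix integers $n$ and $r$ with $3\le r\le2^n$. Note that $n\ge2$.

\subsection{The equation}\label{ssec:eq}
Let $s_1,\ldots,s_n$ be affine coordinates on $\PP^n_\kk$, and set $K_0=\kk(s_1,\ldots,s_n)$. We say that $b\in\kk[s_1,\ldots,s_n]$ is \emph{admissible} if:
\begin{enumerate}[(i)]
\item it has degree $\delta\ge n+2$;
\item its homogenization defines a smooth hypersurface $\Delta\subset\PP^n_\kk$;
\item $\partial b/\partial s_n\ne0$.
\end{enumerate}
A general polynomial of degree $\delta\ge n+2$ is admissible. If $\delta$ is moreover odd, so is $1+s_1^\delta+\cdots+s_n^\delta$.

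Let $b$ be admissible. Then $\Delta$ is irreducible and $\partial b/\partial s_n$ does not vanish identically on it. Therefore $s_1,\ldots,s_{n-1},b$ are $2$--independent in $K_0$, and the restrictions of $s_1,\ldots,s_{n-1}$ are $2$--independent in $\kk(\Delta)$.

Choose distinct elements $c_1,\ldots,c_r$ among the $2^n$ polynomials
\begin{equation}\label{eq:c}
s^I,\quad b\,s^I,\qquad I\subset\{1,\ldots,n-1\},
\end{equation}
with $c_1=1$ and $c_2=s_1$, and set
\begin{equation}\label{eq:q}
q=c_1x_1^2+\cdots+c_rx_r^2+b\,x_1x_2 .
\end{equation}
Let $Q\subset\PP^{r-1}_{K_0}$ be the quadric $q=0$. Over an algebraic closure of $K_0$ one has $q=b\,x_1x_2+\ell^2$, where the linear form $\ell$ involves $x_3$. So $Q$ is geometrically integral, and $K_0(Q)/K_0$ is separable.

Let $d$ be any integer not smaller than the degrees of the coefficients of $q$. Homogenizing these coefficients to degree $d$, we obtain a hypersurface
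\[
X_0\subset\PP^n_\kk\times\PP^{r-1}_\kk,\qquad \pi\colon X_0\to\PP^n_\kk,
\]
and the generic fibre of $\pi$ is $Q$. The scheme $X_0$ may have a further component over the hyperplane at infinity. This will not matter.

\subsection{The generic fibre}

\begin{lemma}\label{lem:val}
Let $\cO\supset\kk$ be a discrete valuation ring whose fraction field contains $K_0$, with uniformizer $t$ and residue field $E$. Suppose that $s_1,\ldots,s_{n-1}$ lie in $\cO$ and have $2$--independent residues, and that $b=t^eu$ with $e>0$ and $u$ a unit. If $q$ is isotropic over $\Frac\cO$, then $e$ is even and $\bar u\in E^2(\bar s_1,\ldots,\bar s_{n-1})$.
\end{lemma}

\begin{proof}
Let $v$ be the valuation and let $x\neq 0$ be an isotropic vector. Rename $x_j$ as $y_I$ if $c_j=s^I$, and as $z_I$ if $c_j=bs^I$. Set the remaining $y_I$ and $z_I$ equal to zero. Then
\begin{equation}\label{eq:yz}
\sum_I s^Iy_I^2+b\,y_\emptyset\,y_{\{1\}}=b\sum_I s^Iz_I^2 .
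\end{equation}
Put $\alpha=\min_I v(y_I)$ and $\zeta=\min_I v(z_I)$. The $\bar s^I$ are linearly independent over $E^2$, so
\[
v\Big(\sum_I s^Iy_I^2\Big)=2\alpha,\qquad v\Big(\sum_I s^Iz_I^2\Big)=2\zeta .
\]
Moreover $v(b\,y_\emptyset y_{\{1\}})\ge 2\alpha+e$. Hence the two sides of \eqref{eq:yz} have valuations $2\alpha$ and $e+2\zeta$. As $x\ne0$, both $\alpha$ and $\zeta$ are finite, and $e=2(\alpha-\zeta)$.

Divide \eqref{eq:yz} by $t^{2\alpha}$ and reduce modulo $t$. This exhibits $\bar u$ as a quotient of two non--zero $E^2$--linear combinations of the $\bar s^I$.
\end{proof}

We say that a finite separable extension $K_1/K_0$ is \emph{unramified along $\Delta$} if the normalization of $\PP^n_\kk$ in $K_1$ is \'etale over the generic point of $\Delta$. For a given $K_1$, this fails only for finitely many $\Delta$.

\begin{lemma}\label{lem:index}
If $K_1/K_0$ is unramified along $\Delta$, then $q_{K_1}$ is anisotropic and $i_1(q_{K_1})=1$.
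\end{lemma}

\begin{proof}
A valuation ring of $K_1$ lying over $\Delta$ has uniformizer $b$, and its residue field is separable over $\kk(\Delta)$. So it satisfies the hypotheses of Lemma \ref{lem:val} with $e=1$, and $q_{K_1}$ is anisotropic.

Let $\Lambda\subset K_1(Q)^r$ be a subspace on which $q$ vanishes. The radical of the polar form of $q$ is $\{x_1=x_2=0\}$. On it, $q$ restricts to $\sum_{j\ge3}c_jx_j^2$. This form is anisotropic over $K_1(Q)$, because $K_1(Q)/K_0$ is separable and so $s_1,\ldots,s_{n-1},b$ remain $2$--independent. Hence $\Lambda$ injects into the quotient by the radical. This quotient is a plane on which the polar form is non--degenerate, whereas the polar form vanishes on $\Lambda$. Thus $\dim\Lambda\le1$.
\end{proof}

\subsection{Adjoint forms}
Consider the rational $n$--forms
\[
\omega_0=\frac{ds_1\wedge\cdots\wedge ds_n}{b},\qquad \omega_i=s_i\,\omega_0\quad(1\le i\le n).
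\]
The form $\omega_0$ vanishes to order $\delta-n-1\ge1$ along the hyperplane at infinity. So $\omega_0,\ldots,\omega_n$ all lie in $H^0(\PP^n_\kk,\Omega^n(\Delta))$.

Let $\omega\in H^0(\PP^n_\kk,\Omega^n(\Delta))$, let $F$ be a finitely generated extension of $\kk$, and let $P\in X_0(F)$. We define $\omega(P)\in\Omega^n_F$ by
\[
\omega(P)=
\begin{cases}
(\pi\circ P)^*\omega&\text{if }\pi(P)\notin\Delta(F),\\
0&\text{if }\pi(P)\in\Delta(F).
\end{cases}
\]

\begin{prop}\label{prop:const}
If $P,P'\in X_0(F)$ are $R$--equivalent, then $\omega(P)=\omega(P')$.
\end{prop}

\begin{proof}
We may assume that $P$ and $P'$ are directly linked by $\gamma\colon\PP^1_F\to X_0$. Set $\beta=\pi\circ\gamma$. If $\beta$ maps $\PP^1_F$ into $\Delta$, both values are zero. Otherwise $\beta^*\omega$ is a rational section of $\Omega^n_{\PP^1_F}$, regular off $\beta^{-1}(\Delta)$.

\begin{claim}\label{cl:reg}
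Let $z$ be a closed point of $\PP^1_F$ with $\beta(z)\in\Delta$, with local ring $\cO$ and residue field $E$. Then $\beta^*\omega$ lies in $\Omega^n_\cO$ and maps to zero in $\Omega^n_E$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $p=\beta(z)$, a scheme--theoretic point of $\Delta$. Since $\Delta$ is smooth, near $p$ we can write
\[
\omega=\frac{df}{f}\wedge\theta,
\]
where $f$ is a local equation of $\Delta$ and $\theta$ is a regular $(n-1)$--form. If $p$ is the generic point of $\Delta$, we take $f=b$ and $\theta=h\,ds_1\wedge\cdots\wedge ds_{n-1}$, with $h$ regular at $p$. Let $t$ be a uniformizer of $\cO$ and write $\beta^*f=t^eu$, with $e>0$ and $u$ a unit. Then
\begin{equation}\label{eq:log}
\beta^*\omega=\Big(e\,\frac{dt}{t}+\frac{du}{u}\Big)\wedge\beta^*\theta .
\end{equation}

Suppose first that $\beta^*\theta$ maps to zero in $\Omega^{n-1}_E$. By \eqref{eq:ker} we have $\beta^*\theta=t\theta_1+dt\wedge\theta_2$, with $\theta_1,\theta_2$ regular. So
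\[
\beta^*\omega=e\,dt\wedge\theta_1+\frac{du}{u}\wedge\beta^*\theta,
\]
which is regular and maps to zero in $\Omega^n_E$.

Suppose next that the image of $\beta^*\theta$ in $\Omega^{n-1}_E$ is non--zero. This image comes from $\Omega^{n-1}_{\kk(p)}$, so $\kk(p)$ has transcendence degree at least $n-1$. Hence $p$ is the generic point of $\Delta$, and $d\bar s_1\wedge\cdots\wedge d\bar s_{n-1}\ne0$ in $\Omega^{n-1}_E$.

The generic point of $\PP^1_F$ is mapped by $\beta$ to a generization of $p$ outside $\Delta$, that is, to the generic point of $\PP^n_\kk$. So $K_0\subset\Frac\cO$, and $\gamma$ provides an isotropic vector of $q$ over $\Frac\cO$. By Lemma \ref{lem:val}, $e$ is even and $d\bar u$ is a linear combination of $d\bar s_1,\ldots,d\bar s_{n-1}$. The first fact shows that \eqref{eq:log} is regular, and the second shows that it maps to zero in $\Omega^n_E$.
\end{proof}

By Claim \ref{cl:reg}, $\beta^*\omega$ is a global section of $\Omega^n_{\PP^1_F}$, and its restriction to any $z\in\PP^1(F)$ is $\omega(\gamma(z))$. On the other hand
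\[
\Omega^n_{\PP^1_F}\cong\big(\Omega^n_F\otimes_F\cO_{\PP^1_F}\big)\oplus\big(\Omega^{n-1}_F\otimes_F\cO_{\PP^1_F}(-2)\big).
\]
So every global section is the pull--back of an element of $\Omega^n_F$, and it has the same restriction to all $F$--points.
\end{proof}

We now combine the information on the base with that on the fibre.

\begin{prop}\label{prop:rigid}
Let $K_1/K_0$ be unramified along $\Delta$, let $F$ be a finite extension of $K_1(Q)$ of odd degree, and let $P\in X_0(F)$ be the point given by the generic point of $Q$. If $P'\in X_0(F)$ is $R$--equivalent to $P$, then $P'$ does not lie on any closed subset of $X_0$ of dimension less than $n+r-2$.
\end{prop}

\begin{proof}
An extension of odd degree is separable in characteristic $2$. So $F/K_0$ is separable and $\omega_0(P)\ne0$. By Proposition \ref{prop:const}, also $\omega_0(P')\ne0$. Hence $\pi(P')$ lies neither on $\Delta$ nor on the hyperplane at infinity. Let $s_1',\ldots,s_n'\in F$ be its coordinates. Applying Proposition \ref{prop:const} again, we find
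\[
s_i'\,\omega_0(P)=s_i'\,\omega_0(P')=\omega_i(P')=\omega_i(P)=s_i\,\omega_0(P).
\]
Therefore $s_i'=s_i$ for all $i$, i.e., $P'$ is a $K_0$--morphism $\Spec F\to Q$.

Since $K_1\subset F$, we can view $P'$ as an $F$--point of $Q_{K_1}$. Let $T\subset Q_{K_1}$ be the closure of its image. By Lemma \ref{lem:index} and Springer's theorem, all closed points of $T$ have even degree over $K_1$. Theorem \ref{thm:KMT} and Lemma \ref{lem:index} give $\dim T\ge r-2$. So the image of $P'$ is the generic point of $Q$, whose closure in $X_0$ has dimension $n+r-2$.
\end{proof}

\section{The incompressibility theorem}\label{sec:thm}

Let $W$ be the ring of Witt vectors of $\kk$. An algebraic closure of $\Frac W$ has the cardinality of the continuum, so it is isomorphic to $\CC$. Fixing an isomorphism, we regard $W$ as a subring of $\CC$. Then $\CC$ carries a $2$--adic valuation with residue field $\kk$. It is the union of the finite extensions of $\Frac W$, and on each of these the valuation is discrete.

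Recall that the \emph{Gauss extension} of a valuation to a purely transcendental extension is the unique one for which the variables are units with algebraically independent residues.

\begin{theorem}\label{thm:lift}
Let $B$ be a complex variety of dimension $n$, and let $3\le r\le2^n$. Suppose we are given:
\begin{enumerate}[(i)]
\item a valuation $w$ of $\CC(B)$ extending that of $\CC$, with residue field $K_1$;
\item elements $s_1,\ldots,s_n$ of its valuation ring whose residues are algebraically independent over $\kk$ and generate a subfield, identified with $K_0$, over which $K_1$ is finite and separable;
\item an admissible polynomial $b$ such that $K_1/K_0$ is unramified along $\Delta$;
\item a quadratic form $\tilde q$ in $x_1,\ldots,x_r$, with coefficients in $W[s_1,\ldots,s_n]$, which reduces modulo $2$ to the form $q$ in \eqref{eq:q}.
\end{enumerate}
Let $X\to B$ be a variety whose generic fibre is the quadric $\tilde q=0$. Then $X$ is stably $2$--incompressible.
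\end{theorem}

\begin{proof}
Let $d$ be the largest degree of a coefficient of $\tilde q$, and let
\[
\cX\subset\PP^n_W\times_W\PP^{r-1}_W
\]
be defined by the homogenization of $\tilde q$ to bidegree $(d,2)$. Its special fibre is the scheme $X_0$ of \S\ref{ssec:eq}.

Set $L=\CC(X)$. In the chart $x_1=1$, this field is obtained from $\CC(B)(x_3,\ldots,x_r)$ by adjoining a root $x_2$ of $\tilde q(1,x_2,\ldots,x_r)$. The functions $s_i$ and $x_j$ define a point $\xi\in\cX(L)$.

Take the Gauss extension of $w$ to $\CC(B)(x_3,\ldots,x_r)$, and extend it to $L$. We keep the name $w$. As a polynomial in $x_2$, the equation $\tilde q(1,x_2,\ldots,x_r)$ has integral coefficients and its leading coefficient is a unit. Its reduction is irreducible over $K_1(x_3,\ldots,x_r)$, since $Q$ is geometrically integral. Therefore the residue field of $L$ is $K_1(Q)$, and $\xi$ specializes to the generic point of $Q$.

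Assume that $X$ is not stably $2$--incompressible. By Lemma \ref{lem:inc}(ii), there are an extension $M/L$ of odd degree, a closed subvariety $Z\subset\cX_\CC$ with $\dim Z<n+r-2$, and a point $\xi'\in Z(M)$ directly linked to $\xi$.

We first descend to a discretely valued field. The fields $L$ and $M$ are finite over $\CC(s,x)$, where $(s,x)$ stands for $(s_1,\ldots,s_n,x_3,\ldots,x_r)$. So, for every sufficiently large finite extension $K'$ of $\Frac W$, there are finite extensions
\[
K'(s,x)\subset L'\subset M',\qquad\text{with}\quad L=L'\otimes_{K'}\CC,\quad M=M'\otimes_{K'}\CC .
\]
Enlarging $K'$, we may assume that $Z$ is defined over $K'$, that $\xi$ is defined over $L'$, and that $\xi'$ and the link are defined over $M'$. Since $K_1(Q)$ is finitely generated over $\kk$, we may also assume that it is the residue field of $L'$. The restriction of $w$ to $K'(s,x)$ is the Gauss extension of a discrete valuation, so $w$ is discrete on $L'$.

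The extension $M'/L'$ is separable of odd degree. Its degree is $\sum e_if_i$, where $e_i$ and $f_i$ are the ramification indices and the residue degrees of the extensions of $w|_{L'}$ to $M'$. So some $f_i$ is odd. Let $A\subset M'$ be the corresponding discrete valuation ring. Its residue field $F$ has odd degree over $K_1(Q)$.

Let $P,P'\in X_0(F)$ be the specializations of $\xi$ and $\xi'$ with respect to $A$. Then $P$ is given by the generic point of $Q$, and $P'$ is $R$--equivalent to $P$ by Lemma \ref{lem:spec}. Let $W'\subset A$ be the valuation ring of $K'$, whose residue field is $\kk$. The closure of $Z$ in $\cX_{W'}$ is flat and projective over $W'$. So its special fibre is a closed subset of $X_0$ of dimension $\dim Z<n+r-2$. It contains $P'$, and this contradicts Proposition \ref{prop:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Take an admissible $b$ of degree $n+2$. The coefficients of $q$ then have degree at most $2n+1$. If $r\le2^{n-1}$, we choose all the $c_j$ among the $s^I$, and the coefficients have degree at most $n+2$. In both cases these degrees are at most $d$.

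Each coset of $2W$ in $W$ is uncountable. So we can lift $q$ to a bihomogeneous form $\tilde q$ of bidegree $(d,2)$ over $W$ whose coefficients are algebraically independent over $\QQ$.

A very general complex hypersurface $X$ of bidegree $(d,2)$ also has an equation with algebraically independent coefficients. We can choose the isomorphism between $\CC$ and an algebraic closure of $\Frac W$ so that this equation corresponds to $\tilde q$. Now apply Theorem \ref{thm:lift} to $B=\PP^n$, with the Gauss valuation and $K_1=K_0$.

(ii) Choose a transcendence basis of $\CC(B)$ over $\CC$, take the corresponding Gauss valuation, and extend it to a valuation $w$ of $\CC(B)$. The residue field $K_1$ is finitely generated of transcendence degree $n$ over the perfect field $\kk$. So it has a separating transcendence basis, which we lift to $s_1,\ldots,s_n\in\CC(B)$.

A general $b$ of degree $n+2$ is admissible, and $K_1/K_0$ is unramified along its hypersurface $\Delta$. Lift $b$ to $\tilde b\in W[s_1,\ldots,s_n]$, and define $\tilde q$ by \eqref{eq:c} and \eqref{eq:q} with $\tilde b$ in place of $b$. This form is non--degenerate over $\CC(B)$, because $\tilde b^2-4s_1\ne0$. Hence it defines a quadric bundle of rank $r$, and Theorem \ref{thm:lift} applies.
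\end{proof}

\begin{remark}\label{rem:degree}
We do not know the smallest $d$ for which Theorem \ref{thm:main}(i) holds. For $r=2^n$, however, it must grow linearly with $n$.

Indeed, an equation of bidegree $(d,2)$ is a combination of $\binom{n+d}{d}$ quadratic forms with constant coefficients. If $r>\binom{n+d}{d}$, these have a common zero, which gives a section. If $d\le n/4$, then
\[
\binom{n+d}{d}\le5^d\Big(\frac54\Big)^n\le\Big(\frac{5^{5/4}}{4}\Big)^n<2^n .
\]
So a general hypersurface with $r=2^n$ and $d\le n/4$ is rational.
\end{remark}

\section{Applications}\label{sec:appl}

Theorem \ref{thm:lift} involves no generality assumption on the lift $\tilde q$. It therefore gives explicit examples, and these strengthen Theorem \ref{thm:Sch} for $(n,r)\ne(2,3)$.

\begin{prop}\label{prop:explicit}
Let $3\le r\le2^n$, let $\delta\ge n+2$ be odd, and set $b=1+s_1^\delta+\cdots+s_n^\delta$. Choose $c_1=1$, $c_2=s_1$, $c_3,\ldots,c_r$ distinct among the polynomials \eqref{eq:c}, taken with integer coefficients. Then the complex quadric bundle
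\[
c_1x_1^2+\cdots+c_rx_r^2+b\,x_1x_2=0
\]
is stably $2$--incompressible. If $(n,r)\ne(2,3)$, the $c_j$ can be chosen so that it has a unirational parametrization of degree $2$.
\end{prop}

\begin{proof}
The first assertion is Theorem \ref{thm:lift} with $B=\PP^n$.

If $n\ge3$, take $c_3=s_2$. The form is then isotropic over $\CC(s_1,\ldots,s_n)(\sqrt{-s_2})$. If $(n,r)=(2,4)$, we have $\{c_3,c_4\}=\{b,bs_1\}$, and the form is isotropic over $\CC(\sqrt{-s_1},s_2)$. In both cases the quadric becomes rational over a quadratic extension of the function field of the base, and this extension is itself rational.
\end{proof}

\begin{remark}
The term $b\,x_1x_2$ cannot be omitted. Without it, for $r=2^n$, the equation reads $\varphi(y)+b\,\varphi(z)=0$, where $\varphi=\sum_I s^Iy_I^2$ is a Pfister form. Since $\varphi$ is isometric to $\varphi(z)\varphi$, this variety is birational to the product of $\{\varphi(y)+b=0\}$ with $\PP^{2^{n-1}-1}$. So it is ruled.
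\end{remark}

In smooth projective families of complex varieties, uniruledness is a deformation invariant and ruledness is preserved under specialization, see \cite[\S IV.1]{Ko96}. Rationality is not a deformation invariant by \cite{HPT}; see also \cite{S1}, and \cite{KKPY} for cubic fourfolds. The next proposition shows that a rational variety can even deform to one which is not stably birational to any variety of smaller dimension.

\begin{prop}\label{prop:def}
If $m=4$ or $m\ge6$, there is a smooth projective family of $m$--dimensional complex varieties, over an irreducible base, which has a rational fibre and whose very general fibre is stably $2$--incompressible. For every $m\ge4$, ruledness is not a deformation invariant of smooth projective varieties of dimension $m$.
\end{prop}

\begin{proof}
Let $n+2\le r\le2^n$ and $d=2n+1$. Consider the family of all smooth hypersurfaces of bidegree $(d,2)$ in $\PP^n\times\PP^{r-1}$. Its very general member is stably $2$--incompressible by Theorem \ref{thm:main}(i).

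The hypersurfaces containing $\Sigma=\PP^n\times\{(1:0:\cdots:0)\}$ have equations
\[
x_1\sum_{j=2}^r a_jx_j+\sum_{2\le i\le j\le r}a_{ij}x_ix_j=0,
\]
where the $a_j$ and $a_{ij}$ are forms of degree $d$. A general one is smooth off $\Sigma$ by Bertini's theorem. It is smooth along $\Sigma$ as well, because the $r-1>n$ forms $a_j$ have no common zero. It is rational, since its equation is linear in $x_1$.

For a given $n$, the dimension $m=n+r-2$ runs from $2n$ to $2^n+n-2$. As $n\ge2$ varies, this covers $m=4$ and all $m\ge6$.

It remains to treat the last assertion for $m=5$. Multiply the family of fourfolds by an elliptic curve $C$. If $X\times C$ is birational to $Y\times\PP^1$, then the projection to $C$ factors through $Y$. Restricting to a general fibre over $C$, we see that $X$ is ruled. So the new family has both ruled and non--ruled fibres.
\end{proof}

\end{document}
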